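\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\SL}{\mathrm{SL}}

\title{Varieties with infinitely many twists over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
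We prove that a smooth affine variety over a finite field can have infinitely many twists.
More generally, over every field $k$ which is not separably closed, we construct a smooth affine variety
with $\max(\aleph_0, |k|)$ twists. This is the largest possible number, and it answers questions of Bot.
Over every finite field, we show that $\SL_2 \times \Aff^1$ has infinitely many twists,
and so does $\Aff^n$ for each $n \geq 4$.

AMS 2020 mathematics subject classification: primary: 14G15, 14R10, 14R20; secondary: 11G25, 12G05, 14J50.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over a field $k$.
A \emph{twist}, or \emph{form}, of $X$ is a $k$-variety which becomes isomorphic to $X$ over a separable closure of $k$.
Twists are counted up to $k$-isomorphism.
If $k$ has many extensions of a given degree, then there are often infinitely many of them;
the quadratic twists of an elliptic curve over $\QQ$ are an example.

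The situation is different when $k$ is $\FF_q$, $\QQ_p$ or $\mathbb{R}$.
Borel and Serre proved finiteness theorems for Galois cohomology over such fields \cite{BS}.
Over $\FF_q$ there are two more reasons to expect few twists.
Automorphisms which lie in a connected algebraic group give trivial twists, by Lang's theorem \cite{Lang},
and a family of varieties of finite type has only finitely many members over $\FF_q$.
This suggests the question: does every variety over a finite field have only finitely many twists?

Over larger fields, finiteness is known to fail.
Lesieutre constructed a projective variety with infinitely many twists split by a quadratic extension \cite{Les},
and Dinh and Oguiso found a projective surface with infinitely many real forms \cite{DO}.
These constructions need a ground field which is not algebraic over $\FF_p$.
Dubouloz, Freudenburg and Moser-Jauslin gave smooth affine varieties with infinitely many real forms \cite{DFM},
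and Bot gave a smooth affine surface with uncountably many \cite{Bot}.
Bot then asked whether an arbitrary field $k$ has an affine variety with infinitely, or uncountably, many forms;
whether the number can be $|k|$ when $k \subset \mathbb{C}$ is not algebraically closed;
and what happens for $\QQ_p$ and $\mathbb{C}(t)$ \cite[Questions 1.3--1.5]{Bot}.
We know of no earlier example with infinitely many twists over a finite field.

In this paper, we answer these questions for all fields.
Suppose that $K/k$ is a separable extension of degree $d \geq 2$, with norm form $N_K$.
In Section \ref{Sany}, we prove that the smooth affine variety
\[
V_K=\{N_K(w_1, \ldots, w_d) = zt-1\} \times \Aff^1
\]
has $\max(\aleph_0,|k|)$ twists which become trivial exactly over the fields containing a copy of $K$
(Theorem \ref{Tany}).
Thus the only fields without such examples are the separably closed ones.
Taking $d=2$ shows that $\SL_2 \times \Aff^1$ has infinitely many twists over every finite field (Corollary \ref{Csl2}).
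In characteristic $p$, we show in Section \ref{Schar} that $\Aff^{d+2}$ also has infinitely many twists (Theorem \ref{Tchar}).
Over $\FF_q$, this applies to $\Aff^n$ for all $n \geq 4$ (Corollary \ref{Cfinite}).
In contrast, $\Aff^2$ has no nontrivial twist over any field \cite{Kam}.
Our method does not apply to projective varieties or in dimension less than $4$.

The earlier sections contain the general theory, which is valid in every characteristic.
Section \ref{Sback} collects the facts we need about twists and actions of the additive group $\Ga$.
In Section \ref{Snorm}, we twist the hypersurface $u_1 \cdots u_d=f(z,t)$ by permutations of the $u_i$,
which gives the hypersurface $N_K(w)=f(z,t)$.
Over $K$, many choices of $f$ give isomorphic cylinders (Proposition \ref{Pcyl}).
This step is Asanuma's method \cite{Asa}.

In Section \ref{Sdeg}, we prove an inequality for degree functions on these hypersurfaces (Proposition \ref{Pkey}).
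In Section \ref{Srigid}, we use it to tell the cylinders apart over $k$.
When $f$ is complicated enough, every nontrivial $\Ga$-action singles out one of the $u_i$.
So no such action survives a twist which moves all of the $u_i$ (Proposition \ref{Prigid}),
and the plane curve $f=0$ can then be recovered from the cylinder (Proposition \ref{Piso}).
The use of $\Ga$-actions to distinguish varieties of Asanuma's type is due to Gupta \cite{Gup}.
Real twists of the surfaces $u_1u_2=f(z)$, including those which exchange $u_1$ and $u_2$, are classified in \cite{BBP};
each of those surfaces has finitely many.

\section{Background: twists and additive group actions} \label{Sback}

Let $k$ be a field with algebraic closure $\kb$.
Varieties are geometrically integral, and $\OO(X)$ denotes the coordinate ring of an affine variety $X$.

\subsection{Twists and Frobenius conjugacy classes}\mbox{}\\

Let $X/k$ be an affine variety and let $k_s$ be the separable closure of $k$.
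By Galois descent, the twists of $X$ are in bijection with $H^1(\mathrm{Gal}(k_s/k), \Aut(X_{k_s}))$ \cite[III.1]{Serre}.
Each of them is affine of finite type, so there are at most $\max(\aleph_0,|k|)$ of them.

When $k=\FF_q$, a cocycle is determined by its value $g$ at the Frobenius element $Fr$.
Two cocycles $g$ and $g'$ give the same twist if and only if they are Frobenius conjugate,
meaning that $g'=h^{-1} g\, Fr(h)$ for some $h \in \Aut(X_{\kb})$.

\subsection{Rigid varieties}

\begin{definition}
An affine variety $Y/k$ is \emph{rigid} if every action of $\Ga$ on $Y$ which is defined over $k$ is trivial.
\end{definition}

The next result holds in every characteristic.

\begin{theorem} \label{TCML} \cite[Sections 2 and 3]{CML}
Let $R$ be a finitely generated domain over a field.
\begin{enumerate}
\item Suppose that $\Ga$ acts nontrivially on $R$, with ring of invariants $R_0$.
Then $R[1/c]$ is a polynomial ring in one variable over $R_0[1/c]$, for some nonzero $c \in R_0$.
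\item If $R$ has no nontrivial $\Ga$-action, then every $\Ga$-action on the polynomial ring $R[v]$ fixes $R$ pointwise.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{Ccancel}
Let $Y$ and $Y'$ be affine varieties over $k$.
If $Y$ is rigid and $Y \times \Aff^1 \simeq_k Y' \times \Aff^1$, then $Y \simeq_k Y'$.
\end{corollary}

\begin{proof}
Write $R[v]=R'[v']$, where $R=\OO(Y)$ and $R'=\OO(Y')$.
Translation of $v'$ is a $\Ga$-action whose ring of invariants is $R'$, so $R \subset R'$ by Theorem \ref{TCML}(2).
These rings have the same transcendence degree and $R$ is algebraically closed in $R[v]$. Hence $R=R'$.
\end{proof}

\subsection{Non-archimedean estimates}\mbox{}\\

Let $\EE$ be an algebraically closed field which is complete for a nontrivial non-archimedean absolute value.
Let $\mathfrak{o}$ be its valuation ring and $\mathfrak{m}$ the maximal ideal.
We use the following standard forms of Hensel's lemma and of Cauchy's estimate.

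\begin{lemma} \label{Lanalysis}\mbox{}
\begin{enumerate}
\item Let $\Psi \in \mathfrak{o}[[x_1, \ldots, x_n]]^n$ satisfy $\Psi(0)=0$, and let $J \neq 0$ be its Jacobian determinant at $0$.
If $c \in \EE^n$ and $|c_i| < |J|^2$ for all $i$, then $\Psi(x)=c$ for some $x \in \mathfrak{m}^n$.
\item Let $G \in \EE[\epsilon_1, \ldots, \epsilon_n]$.
Suppose that $|G(\epsilon)| \leq b$ whenever $|\epsilon_i| < \rho$ for all $i$.
Then the coefficient in $G$ of each monomial of total degree $r$ has absolute value at most $b\rho^{-r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $M$ be the Jacobian matrix at $0$ and $M^*$ its adjugate.
Write $\Psi(Jx)=JMx+J^2Q(x)$, where $Q$ has coefficients in $\mathfrak{o}$ and no terms of degree less than $2$.
The equation $\Psi(Jx)=c$ is equivalent to $x=M^*(c/J^2-Q(x))$.
The right hand side is a contraction of the closed polydisc of radius $\max_i |c_i/J^2|<1$, so it has a fixed point.
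\item For $\rho' \in |\EE^*|$, the supremum of $|G|$ on the closed polydisc of radius $\rho'$ equals the Gauss norm of that radius.
Let $\rho'$ increase to $\rho$. \qedhere
\end{enumerate}
\end{proof}

\section{Norm hypersurfaces} \label{Snorm}

Let $K$ be a finite \'etale $k$-algebra of degree $d \geq 2$.
Choose a basis $e_1, \ldots, e_d$ of $K$ and let $N_K \in k[w_1, \ldots, w_d]$ be the norm of $\sum_j w_je_j$.
Throughout, $f \in k[z,t]$ is a nonconstant polynomial whose zero scheme $C_f \subset \Aff^2$ is smooth.

\subsection{Twists by permutations}

\begin{definition}
Let $Y(K,f) \subset \Aff^{d+2}$ be the hypersurface $N_K(w)=f(z,t)$, and let $X(K,f)=Y(K,f) \times \Aff^1$.
\end{definition}

Let $\iota_1, \ldots, \iota_d$ be the $k$-homomorphisms $K \to \kb$ and let $u_i=\sum_j \iota_i(e_j)w_j$.
The $u_i$ are independent linear forms whose product is $N_K$. Thus
\begin{equation} \label{EB}
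B:=\OO(Y(K,f)) \otimes_k \kb = \kb[u_1, \ldots, u_d,z,t]/(u_1 \cdots u_d-f).
\end{equation}
The group $\Gamma=\Aut(\kb/k)$ acts on $B$. It fixes $z$ and $t$, and it permutes the $u_i$ as it permutes the $\iota_i$.
In other words, $Y(K,f)$ is the twist of $Y(k^d,f)$ by this permutation action.
For example, $Y(\FF_{q^d},f)$ is the twist over $\FF_q$ by a $d$-cycle.

The equation in \eqref{EB} is linear in $u_d$ with coprime coefficients, so $B$ is a domain, with fraction field
$\kb(z,t,u_1, \ldots, u_{d-1})$.
A singular point of $Y(K,f)$ would lie over a singular point of $C_f$.
So $Y(K,f)$ is a smooth variety of dimension $d+1$.
Over $\kb$, its canonical bundle is generated by the Poincar\'e residue
\begin{equation} \label{EOmega}
\Omega = dz \wedge dt \wedge \frac{du_1}{u_1} \wedge \cdots \wedge \frac{du_{d-1}}{u_{d-1}}.
\end{equation}
Since $\sum_i du_i/u_i=df/f$, reordering the $u_i$ changes $\Omega$ at most by a sign.

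\subsection{Isomorphisms between cylinders}\mbox{}\\

The argument in this subsection goes back to \cite{Asa}; we phrase it in terms of affine modifications \cite{KZ}.

\begin{definition}
Write $f \sim f'$ if some automorphism of the $k$-algebra $k[z,t,v]$ takes the ideal $(f,v)$ to the ideal $(f',v)$.
\end{definition}

\begin{remark} \label{Rmoves}
A closed embedding of a curve $C$ in $\Aff^3$ is a triple of generators of $\OO(C)$,
and $(f,v)$ is the ideal of the embedding $(z,t,0)$ of $C_f$.
Automorphisms of $\Aff^3$ allow us to permute the entries of a triple and to add to one entry a polynomial in the other two.
In particular, if two of the entries generate $\OO(C)$, then the third can be replaced by any element of $\OO(C)$.
\end{remark}

\begin{proposition} \label{Pcyl}
Suppose that $f \sim f'$ and that $L/k$ is a field extension admitting a $k$-homomorphism $K \to L$.
Then $X(K,f) \simeq_L X(K,f')$.
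\end{proposition}

\begin{proof}
By hypothesis, $K \otimes_k L \simeq L \times K'$ for an \'etale $L$-algebra $K'$.
After a linear change of coordinates over $L$, we can write $N_K=w_1 \nu$ with $0 \neq \nu \in R:=L[w_2, \ldots, w_d]$.
As $\OO(Y(K,f)_L)$ is a domain, it is the subring $R[z,t,f/\nu]$ of $R[1/\nu][z,t]$.

For an ideal $\mathfrak{a} \subset k[z,t,v]$, let $M(\mathfrak{a})$ be the subring of $R[1/\nu][z,t,v]$
generated by $R[z,t,v]$ and $\nu^{-1}\mathfrak{a}$.
An automorphism of $k[z,t,v]$ which takes $\mathfrak{a}$ to $\mathfrak{a}'$ extends to an automorphism over $R[1/\nu]$
which takes $M(\mathfrak{a})$ to $M(\mathfrak{a}')$.
The result follows because
\[
M((f,v))=R[z,t,f/\nu][v/\nu] \simeq \OO(X(K,f)_L),
\]
and similarly for $f'$.
\end{proof}

\section{Degree functions} \label{Sdeg}

In this section, $B$ is the ring in \eqref{EB}.

\subsection{Admissible degree functions}

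\begin{definition} \label{Dadm}
A \emph{chart} consists of a smooth $\kb$-domain $A$ with \'etale coordinates $y_1, \ldots, y_d$,
and an inclusion of $\kb$-algebras $B \subset A[T,T^{-1}]$ such that $\Frac(B)=\Frac(A)(T)$.
Its \emph{degree function} is $\delta=\deg_T$ on $\Frac(B)$. Define $\omega \in \Frac(B)^*$ by
\[
\Omega=\omega\, \frac{dT}{T} \wedge dy_1 \wedge \cdots \wedge dy_d.
\]
The chart and its degree function are \emph{admissible} if $\delta(\omega) \geq 0$ and $\delta(h) \geq 0$ for all nonzero $h \in B$.
In this case, we write
\[
\sigma=\delta(z)+\delta(t).
\]
\end{definition}

If $\delta \geq 0$ on $B \setminus \{0\}$, then the units of $B$ have degree $0$.
So any other generator of the canonical bundle can be used in place of $\Omega$,
and admissibility depends only on the $\kb$-algebra $B$, not on the presentation \eqref{EB}.

\begin{lemma} \label{Lbasic}
Suppose that $\delta$ is admissible.
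\begin{enumerate}
\item Then $\delta(f)=\sum_i \delta(u_i)$ and $\sigma \geq 1$.
\item Let $h_0, \ldots, h_d \in B$ be nonzero and write
$\frac{dh_0}{h_0} \wedge \cdots \wedge \frac{dh_d}{h_d}=J \frac{dT}{T} \wedge dy_1 \wedge \cdots \wedge dy_d$.
Then $\delta(J) \leq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item The equality follows from \eqref{EB}.
If $\sigma=0$, then $\delta(f)=0$ and so $\delta(u_i)=0$ for all $i$.
Then $\delta$ vanishes on $B \setminus \{0\}$, hence on $\Frac(B)^*$. This contradicts $\delta(T)=1$.
\item The derivations $T \partial/\partial T$ and $\partial/\partial y_j$ of $A[T,T^{-1}]$ do not increase $\delta$.
So $J$ is the determinant of a matrix whose entries have degree at most $0$. \qedhere
\end{enumerate}
\end{proof}

We need two kinds of admissible degree functions.

\begin{lemma} \label{Lstandard}
There is a $\Gamma$-invariant admissible degree function $\delta$ on $B$ such that $\delta(h) \leq d \cdot \deg(h)$
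for all $h \in \kb[z,t]$.
\end{lemma}

\begin{proof}
Let $n=\deg(f)$, $\alpha=d/\gcd(d,n)$ and $\beta=n/\gcd(d,n)$.
The ring $B$ is contained in the ring of Laurent polynomials in $z,t,u_1, \ldots, u_{d-1}$.
Give $z$ and $t$ weight $\alpha$, and give $u_1, \ldots, u_{d-1}$ weight $\beta$.
Since $\gcd(\alpha,\beta)=1$, the group of monomials has a basis $T, y_1, \ldots, y_d$ in which $T$ has weight $1$
and each $y_j$ has weight $0$.
This gives a chart with $A=\kb[y_1^{\pm 1}, \ldots, y_d^{\pm 1}]$.
Here $\omega=\pm zt/(y_1 \cdots y_d)$ has positive degree, and $\delta(u_d)=n\alpha-(d-1)\beta=\beta$.

Each $F \in B$ is a sum $\sum_m F_m u^m$, with $F_m \in \kb[z,t]$ and with $m \in \ZZ_{\geq 0}^d$ ranging over vectors having a zero entry.
Distinct $m$ give distinct monomials in $u_1, \ldots, u_{d-1}$ after substituting $u_d=f/(u_1 \cdots u_{d-1})$. Hence
\[
\delta(F)=\max_{m} \Big( \alpha \deg(F_m)+\beta \sum_i m_i \Big).
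\]
This is nonnegative when $F \neq 0$, and it is unchanged by $\Gamma$. Finally, $\alpha \leq d$.
\end{proof}

\begin{lemma} \label{Laction}
Suppose that $Y(K,f)$ is not rigid.
Then there is an admissible chart whose degree function is $\Gamma$-invariant and for which $\Frac(A)=\Frac(B_0)$,
where $B_0$ is a subring of $A \cap B$.
\end{lemma}

\begin{proof}
A nontrivial $\Ga$-action over $k$ gives a coaction $\varphi \colon B \to B[\xi]$ which commutes with $\Gamma$.
Let $B_0$ be its ring of invariants.
By Theorem \ref{TCML}(1), $B[1/c]=A[T]$ with $A=B_0[1/c]$.
The ring $A \simeq B[1/c]/(T)$ is finitely generated, so after replacing $c$ by a multiple it is smooth and has \'etale coordinates.
Since $\Omega$ is regular, $\omega \in TA[T]$. Thus this chart is admissible.

Let $r \geq 1$ be the degree of $\varphi(T)$ in $\xi$.
Since $\varphi$ fixes $A$, we have $\deg_\xi \varphi(h)=r\delta(h)$ for all $h \in B$.
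The left hand side is $\Gamma$-invariant, so $\delta$ is too.
\end{proof}

\subsection{The main inequality}\mbox{}\\

For $S \subset \{1, \ldots, d\}$ with $|S| \geq 2$, let $B_S \subset B$ be the $\kb$-subalgebra generated by
$z$, $t$, the product $\prod_{i \in S} u_i$, and the $u_j$ for $j \notin S$.
Then $\Frac(B_S)$ has transcendence degree $d+2-|S|$. When $S=\{1, \ldots, d\}$, we have $B_S=\kb[z,t]$.

The next result limits the cancellation among the terms of an element of $B$.
It is in the spirit of the inequalities of Shestakov--Umirbaev \cite{SU} and Kuroda \cite{Kur}.
Those are proved in characteristic $0$ by repeated differentiation; we use Hensel's lemma instead.

\begin{proposition} \label{Pkey}
Suppose that $\delta$ is admissible. If $F \in B$ and $F \notin B_S$, then
\[
\min_{i \in S} \delta(u_i) \leq \delta(F)+4d\sigma.
\]
\end{proposition}

\begin{proof}
Reorder the $u_i$ so that $d \in S$, and let $S'=S \setminus \{d\}$.
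Define an absolute value on $\Frac(B)$ by $|h|=2^{\delta(h)}$.
Let $\EE$ be a complete algebraically closed extension of this valued field.

\emph{Step 1: Taylor expansion.}
Because $A$ is \'etale over $\kb[y_1, \ldots, y_d]$, there is a $\kb$-algebra homomorphism $A \to A[[x_1, \ldots, x_d]]$
which takes $y_j$ to $y_j+x_j$ and reduces to the identity at $x=0$.
Sending $T$ to $T(1+x_0)$ extends it to a homomorphism
\[
\theta \colon A[T,T^{-1}] \to A[T,T^{-1}][[x_0, \ldots, x_d]].
\]
For $h \neq 0$, each coefficient of $\theta(h)$ has degree at most $\delta(h)$ in $T$.
So $\theta(h)/h$ is in $\mathfrak{o}[[x_0, \ldots, x_d]]$ and has constant term $1$.
Evaluation at a point $x \in \mathfrak{m}^{d+1}$ therefore gives a $\kb$-algebra homomorphism $\theta_x \colon B \to \EE$ such that
\begin{equation} \label{Esize}
|\theta_x(h)|=|h| \quad \text{for all } h \in B.
\end{equation}

\emph{Step 2: rescaling the $u_i$.}
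Let $(h_0, \ldots, h_d)=(z,t,u_1, \ldots, u_{d-1})$ and let $\Psi=(\theta(h_i)/h_i-1)_{0 \leq i \leq d}$.
By \eqref{EOmega}, the Jacobian determinant of $\Psi$ at $0$ is $J=\pm \omega/(zt)$.
Since $\delta(\omega) \geq 0$, it follows that $|J|^2 \geq \rho$, where $\rho=2^{-2\sigma}$.

Choose any $\epsilon_i \in \EE$ with $|\epsilon_i|<\rho$, for $i \in S'$.
By Lemma \ref{Lanalysis}(1), there is $x \in \mathfrak{m}^{d+1}$ such that $\theta_x$ fixes $z$, $t$ and the $u_j$ for $j \notin S$,
while $\theta_x(u_i)=(1+\epsilon_i)u_i$ for $i \in S'$.
Then $\theta_x$ fixes $f$, so $\theta_x(u_d)=u_d \prod_{i \in S'}(1+\epsilon_i)^{-1}$.
In particular, $\theta_x$ fixes $B_S$ pointwise.

\emph{Step 3: estimating the terms of $F$.}
Write $F=\sum_m F_mu^m$, with $F_m \in B_S$ nonzero and with distinct vectors $m \in \ZZ_{\geq 0}^S$, each having a zero entry.
Let $I$ be the largest entry of any of these vectors. Since $F \notin B_S$, we have $I \geq 1$.
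Consider the polynomial
\[
G(\epsilon)=\sum_m F_mu^m \prod_{i \in S'} (1+\epsilon_i)^{m_i-m_d+I}.
\]
Its total degree is at most $2dI$.
For $\epsilon$ and $x$ as in Step 2, $G(\epsilon)=\theta_x(F)\prod_{i \in S'}(1+\epsilon_i)^I$,
so $|G(\epsilon)|=|F|$ by \eqref{Esize}.
By Lemma \ref{Lanalysis}(2), all the coefficients of $G$ have absolute value at most $|F|\rho^{-2dI}$.

The vectors $(m_i-m_d)_{i \in S'}$ are distinct, so the terms $F_mu^m$ are the coefficients of $G$ as a polynomial in the variables $1+\epsilon_i$.
They are $\ZZ$-linear combinations of the coefficients of $G$ in the variables $\epsilon_i$, and hence satisfy the same bound:
\[
\delta(F_mu^m) \leq \delta(F)+4dI\sigma.
\]
Choose $m$ and $i \in S$ with $m_i=I$.
Since $\delta \geq 0$ on $B \setminus \{0\}$, the left hand side is at least $I\delta(u_i)$.
Dividing by $I$, and using $\delta(F) \geq 0$, completes the proof.
\end{proof}

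\section{Rigid twists} \label{Srigid}

\begin{definition}
The polynomial $f$ is \emph{steep} if $\delta(f) \geq 6d^2\sigma$ for every admissible degree function $\delta$ on the ring $B$ in \eqref{EB}.
\end{definition}

\subsection{Twists without additive group actions}\mbox{}\\

The split hypersurface $Y(k^d,f)$ has many $\Ga$-actions. We show that twisting can remove all of them.

\begin{proposition} \label{Prigid}
If $f$ is steep and there is no $k$-homomorphism $K \to k$, then $Y(K,f)$ is rigid.
\end{proposition}

\begin{proof}
Suppose not, and consider the chart from Lemma \ref{Laction}.
Choose $i$ such that $\delta(u_i)$ is maximal.
By the hypothesis on $K$, some element of $\Gamma$ takes $u_i$ to $u_j$ with $j \neq i$.
As $\delta$ is $\Gamma$-invariant, Lemma \ref{Lbasic}(1) gives
\[
\delta(u_j)=\delta(u_i) \geq \delta(f)/d \geq 6d\sigma > 4d\sigma.
\]
Let $S=\{i,j\}$. By Proposition \ref{Pkey}, each element of $B$ of degree $0$ lies in $B_S$.
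Hence $B_0 \subset B_S$ and $\Frac(A) \subset \Frac(B_S)$.
Both fields have transcendence degree $d$, and $\Frac(A)$ is algebraically closed in $\Frac(A)(T)$, so they are equal.
Thus $z,t \in \Frac(A)$ and $\sigma=0$, which contradicts Lemma \ref{Lbasic}(1).
\end{proof}

\begin{corollary} \label{Csplit}
Suppose that $f \sim f_0$, that $Y(K,f_0)$ is not rigid, and that $f$ is steep over every extension of $k$.
Let $L/k$ be a field extension.
Then $X(K,f) \simeq_L X(K,f_0)$ if and only if there is a $k$-homomorphism $K \to L$.
\end{corollary}

\begin{proof}
One direction is Proposition \ref{Pcyl}.
If there is no such homomorphism, then $Y(K,f)_L=Y(K \otimes_k L,f)$ is rigid by Proposition \ref{Prigid},
while $Y(K,f_0)_L$ is not.
By Corollary \ref{Ccancel}, their cylinders are not isomorphic.
\end{proof}

\subsection{Recovering the plane curve}

\begin{proposition} \label{Piso}
Suppose that $K$ is a field and that $f \in k[z,t]$ and $f' \in k[z',t']$ are steep.
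If $X(K,f) \simeq_k X(K,f')$, then $Y(K,f) \simeq_k Y(K,f')$.
Moreover, when their coordinate rings over $\kb$ are identified by such an isomorphism:
\begin{enumerate}
\item $\kb[z,t]=\kb[z',t']$;
\item $f'=cf$ for some $c \in \kb^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{Prigid} and Corollary \ref{Ccancel}.
The identification of the rings commutes with $\Gamma$ because it is defined over $k$.
\begin{enumerate}
\item Apply Lemma \ref{Lstandard} to $Y(K,f')$.
This gives a $\Gamma$-invariant admissible degree function $\delta$ on $B$ with $\delta(z'), \delta(t') \leq d$.
Since $K$ is a field, $\Gamma$ is transitive on the coordinates $u_1, \ldots, u_d$ of $Y(K,f)$.
So $\delta(u_i)=\delta(f)/d \geq 6d\sigma$ for all $i$.
By Proposition \ref{Pkey} with $S=\{1, \ldots, d\}$, every $F \in B \setminus \kb[z,t]$ satisfies $\delta(F) \geq 2d\sigma>d$.
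Thus $z',t' \in \kb[z,t]$. The opposite inclusion holds by symmetry.
\item Consider the projection $\mathrm{Spec}(B) \to \mathrm{Spec}(\kb[z,t])$.
Its fiber over a $\kb$-point of $C_f$ is a union of $d \geq 2$ hyperplanes, and its fibers over the other $\kb$-points are tori.
So $C_f$ is the locus of reducible fibers. By part (1), $f$ and $f'$ have the same zero set.
Both are squarefree, hence they are proportional. \qedhere
\end{enumerate}
\end{proof}

\section{Analysis over an arbitrary field} \label{Sany}

Let $k$ be any field and let $K/k$ be a separable field extension of degree $d \geq 2$.
Let $V_K=X(K,zt-1)$. For an integer $a \geq 18d^2$ and for $\lambda \in k$, define
\begin{equation} \label{Efamily}
\tau=z^3t+\lambda z^2+z+1, \qquad f_{a,\lambda}=z^a\tau^{a+1}-1, \qquad X_{a,\lambda}=X(K,f_{a,\lambda}).
\end{equation}

\begin{theorem} \label{Tany}
The $X_{a,\lambda}$ are smooth affine varieties of dimension $d+2$, with the following properties.
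\begin{enumerate}
\item For a field extension $L/k$, we have $X_{a,\lambda} \simeq_L V_K$ if and only if $K$ embeds in $L$ over $k$.
\item If $X_{a,\lambda} \simeq_k X_{a',\lambda'}$, then $(a,\lambda)=(a',\lambda')$.
\end{enumerate}
In particular, $V_K$ has exactly $\max(\aleph_0,|k|)$ twists.
\end{theorem}

\subsection{Embeddings of the punctured line}

\begin{lemma} \label{Lgm}
Let $f=f_{a,\lambda}$.
\begin{enumerate}
\item The curve $C_f$ is isomorphic to $\Aff^1 \setminus \{0\}$, and $f \sim zt-1$.
\item The polynomial $f$ is steep over every extension of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item The functions $z$ and $\tau$ are units on $C_f$, and $k[z^{\pm 1},t]=k[z^{\pm 1},\tau]$.
Setting $s=z\tau$ gives
\[
\OO(C_f)=k[s^{\pm 1},\tau^{\pm 1}]/(s^a\tau-1)=k[s^{\pm 1}], \qquad z=s^{a+1}.
\]
By Remark \ref{Rmoves}, the following embeddings of $C_f$ differ by automorphisms of $\Aff^3$:
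\[
(z,t,0), \quad (z,t,s), \quad (0,t,s), \quad (s^{-1},t,s), \quad (s^{-1},0,s), \quad (s,s^{-1},0).
\]
The second move uses $z=s^{a+1}$. The third is allowed because $(0,t,s)$ is still a closed embedding, so $t$ and $s$ generate $\OO(C_f)$.
The last embedding has ideal $(zt-1,v)$.
\item Let $\delta$ be admissible.
From \eqref{Efamily}, $\delta(t) \leq \delta(z^3t) \leq \max(\delta(\tau),2\delta(z))$.
So $\sigma \leq 3(\delta(z)+\delta(\tau))$, and $\delta(z^a\tau^{a+1}) \geq a\sigma/3>0$.
Hence $\delta(f) \geq a\sigma/3 \geq 6d^2\sigma$. This argument is valid over any field. \qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Theorem \ref{Tany}}

\begin{proof}[Proof of Theorem \ref{Tany}]
By Lemma \ref{Lgm}(1), the curve $f_{a,\lambda}=0$ is smooth, so the results of Sections \ref{Snorm}--\ref{Srigid} apply.
\begin{enumerate}
\item The hypersurface $N_K(w)=zt-1$ has the nontrivial $\Ga$-action which fixes $z,w_2, \ldots, w_d$ and is given by
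\[
w_1 \mapsto w_1+\xi z, \qquad t \mapsto t+\frac{N_K(w_1+\xi z,w_2, \ldots, w_d)-N_K(w)}{z}.
\]
So the claim follows from Lemma \ref{Lgm} and Corollary \ref{Csplit}.

\item By Proposition \ref{Piso}, there are generators $z',t'$ of $\kb[z,t]$ and $c \in \kb^*$ such that
\[
(z')^{a'}(\tau')^{a'+1}=cz^a\tau^{a+1}+1-c, \quad \text{where } \tau'=(z')^3t'+\lambda'(z')^2+z'+1.
\]
If $c \neq 1$, then the computation in Lemma \ref{Lgm}(1) shows that the zero scheme of the right hand side is $\Aff^1 \setminus \{0\}$.
This is impossible, since the left hand side is not squarefree. So $c=1$.

The polynomial $\tau$ is linear in $t$ with coprime coefficients, so $z$ and $\tau$ are non-associate primes of $\kb[z,t]$.
The same is true of $z'$ and $\tau'$.
By unique factorization, $a=a'$, $z'=\alpha z$ and $\tau'=\beta\tau$, with $\alpha,\beta \in \kb^*$.
Reducing the last equation modulo $z^3$ gives
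\[
\lambda'\alpha^2z^2+\alpha z+1=\beta(\lambda z^2+z+1).
\]
Thus $\beta=1$, $\alpha=1$ and $\lambda=\lambda'$.
\end{enumerate}
There are $\max(\aleph_0,|k|)$ pairs $(a,\lambda)$, which matches the upper bound in Section \ref{Sback}.
\end{proof}

\begin{corollary} \label{Csl2}\mbox{}
\begin{enumerate}
\item There is a smooth affine $k$-variety with infinitely many twists if and only if $k$ is not separably closed.
\item If $k$ has a separable quadratic extension $K$, then the variety $\SL_2 \times \Aff^1$ has $\max(\aleph_0,|k|)$ twists
which become trivial over $K$.
In particular, it has infinitely many twists over $\FF_q$ and continuum many over $\QQ_p$ and over $\mathbb{C}(t)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Over a separably closed field, every twist is trivial by definition. The rest of part (1) is Theorem \ref{Tany}.
For part (2), note that over $K$ the equation $N_K(w)=zt-1$ becomes $zt-u_1u_2=1$.
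\end{proof}

\begin{example}
Let $q \equiv 3 \bmod 4$. For $a \geq 72$, consider the hypersurface in $\Aff^5$, with coordinates $x,y,z,t,v$, given by
\[
x^2+y^2=z^a(z^3t+z+1)^{a+1}-1.
\]
No two of these are isomorphic over $\FF_q$, and all of them are isomorphic to $\SL_2 \times \Aff^1$ over $\FF_{q^2}$.
\end{example}

\begin{remark}
Point counts cannot distinguish the $X_{a,\lambda}$ over $\FF_q$.
Over each $\FF_{q^m}$, the form $N_K$ takes all nonzero values equally often.
So the zeta function of $X(K,f)$ depends only on $K$ and on the zeta function of $C_f$.
\end{remark}

\section{Analysis in characteristic $p$: affine space} \label{Schar}

Let $k$ have characteristic $p>0$ and let $K/k$ be a separable field extension of degree $d \geq 2$.
For a power $a$ of $p$ with $a \geq 18d^2$, define
\[
g=z^a+t^{a+1}, \qquad f_a=g^p+t, \qquad X_a=X(K,f_a).
\]
The curves $f_a=0$ are among the exotic lines of Segre \cite{Seg} and Nagata \cite{Nag}, which are also used in \cite{Asa} and \cite{Gup}.

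\begin{theorem} \label{Tchar}\mbox{}
\begin{enumerate}
\item For a field extension $L/k$, we have $X_a \simeq_L \Aff^{d+2}$ if and only if $K$ embeds in $L$ over $k$.
\item If $X_a \simeq_k X_{a'}$, then $a \leq 3dp(a'+1)$.
\end{enumerate}
In particular, $\Aff^{d+2}$ has infinitely many twists over $k$.
\end{theorem}

\subsection{The lines of Segre and Nagata}

\begin{lemma} \label{Lline}
Let $f=f_a$.
\begin{enumerate}
\item The curve $C_f$ is isomorphic to $\Aff^1$, and $f \sim t$.
\item Every admissible $\delta$ satisfies $\delta(f) \geq a\sigma/3$. So $f$ is steep over every extension of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Note that $f=z^{pa}+t^{p(a+1)}+t$.
It lies in the kernel of the homomorphism $k[z,t] \to k[s]$ given by $z \mapsto -s-s^{p(a+1)}$ and $t \mapsto s^{pa}$.
In $k[s]$, we have $s \in k[z,s^p]$. Iterating shows that $s \in k[z,s^{p^j}]$ for all $j$, so the homomorphism is surjective.
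Its kernel is generated by a polynomial whose degree in $z$ is $[k(s):k(t)]=pa$.
Since $f$ is monic of this degree in $z$, the kernel is $(f)$.

By Remark \ref{Rmoves}, the embeddings $(z,t,0)$, $(z,t,s)$, $(0,0,s)$ and $(s,0,0)$ differ by automorphisms of $\Aff^3$.
The last one has ideal $(t,v)$.

\item We claim that $\delta(g) \geq (a-2)\sigma/3$.
If $a\delta(z) \neq (a+1)\delta(t)$, then $\delta(g)$ is the larger of these two numbers, which is at least $a\sigma/2$.

Suppose that $a\delta(z)=(a+1)\delta(t)$. Then $\delta(z) \leq 2\delta(t)$ and $\sigma \leq 3\delta(t)$.
Since $p \mid a$, we have $dg=t^a dt$. Thus
\[
\frac{t^a}{zg}\,\Omega=\frac{dz}{z} \wedge \frac{dg}{g} \wedge \frac{du_1}{u_1} \wedge \cdots \wedge \frac{du_{d-1}}{u_{d-1}}.
\]
By Lemma \ref{Lbasic}(2), $a\delta(t)+\delta(\omega) \leq \delta(z)+\delta(g)$.
So $\delta(g) \geq (a-2)\delta(t)$, which proves the claim.

It follows that $\delta(g^p) \geq 2(a-2)\sigma/3 \geq a\sigma/3>\delta(t)$. Hence $\delta(f)=\delta(g^p) \geq a\sigma/3$. \qedhere
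\end{enumerate}
\end{proof}

\subsection{Proof of Theorem \ref{Tchar}}

\begin{proof}[Proof of Theorem \ref{Tchar}]\mbox{}
\begin{enumerate}
\item The hypersurface $Y(K,t)$ is a graph, so it is isomorphic to $\Aff^{d+1}$ and is not rigid.
Apply Lemma \ref{Lline} and Corollary \ref{Csplit}.
\item Identify $Y(K,f_a)$ with $Y(K,f_{a'})$ as in Proposition \ref{Piso}, so that $f_a$ and $f_{a'}$ are proportional.
Let $\delta$ be the degree function from Lemma \ref{Lstandard} for $Y(K,f_{a'})$.
By Lemmas \ref{Lbasic}(1) and \ref{Lline}(2),
\[
a/3 \leq \delta(f_a)=\delta(f_{a'}) \leq d \cdot \deg(f_{a'})=dp(a'+1).
\]
\end{enumerate}
By part (2), each $k$-isomorphism class contains only finitely many of the $X_a$.
\end{proof}

\begin{corollary} \label{Cfinite}
For every $q$ and every $n \geq 4$, the affine space $\Aff^n$ has infinitely many twists over $\FF_q$
which become trivial over $\FF_{q^m}$ exactly when $n-2$ divides $m$.
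\end{corollary}

\begin{proof}
Apply Theorem \ref{Tchar} with $K=\FF_{q^{n-2}}$.
\end{proof}

\begin{example}
For $a=2^e$ with $e \geq 7$, the hypersurfaces
\[
x^2+xy+y^2=z^{2a}+t^{2a+2}+t
\]
in $\Aff^5$ are all isomorphic to $\Aff^4$ over $\FF_4$. They fall into infinitely many isomorphism classes over $\FF_2$.
\end{example}

Finally, we translate Theorem \ref{Tchar} back into a statement about automorphisms.

\begin{corollary}
For $d \geq 2$, the group $\Aut(\Aff^{d+2}_{\overline{\FF}_p})$ has infinitely many conjugacy classes of elements of order $d$
which lie in no connected algebraic subgroup.
\end{corollary}

\begin{proof}
By Proposition \ref{Pcyl} and Lemma \ref{Lline}(1), $X(\FF_p^d,f_a) \simeq \Aff^{d+2}$ over $\FF_p$.
Let $c_a$ be the automorphism of $\Aff^{d+2}$ which corresponds to a cyclic permutation of the $u_i$.
For every power $q$ of $p$, the twist over $\FF_q$ by $c_a$ is $X(\FF_{q^d},f_a)$.

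Suppose that $c_a$ lies in a connected algebraic subgroup $H$. Choose $q$ such that $H$ and its action are defined over $\FF_q$.
By Lang's theorem \cite{Lang}, $c_a=h^{-1}Fr(h)$ for some $h \in H(\overline{\FF}_p)$.
Then the twist is trivial, contrary to Theorem \ref{Tchar}(1).

If $c_a$ and $c_{a'}$ are conjugate, then they are conjugate over some $\FF_q$ and give the same twist over that field.
The bound in Theorem \ref{Tchar}(2) does not depend on $q$, so each conjugacy class contains $c_a$ for only finitely many $a$.
\end{proof}

\end{document}
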